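\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\bk}{\mathbf{k}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\PGL}{\mathbf{PGL}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
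\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Ass}{Ass}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\md}{mod}

\title{Determinantal rings and Schubert cycles are universal modulo Frobenius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every positive characteristic, we show that the Frobenius pushforwards of an arbitrary finitely generated ring can be extracted, by one fixed sequence of tensor, Hom and Ext functors, from those of a determinantal ring cogenerated by a minor, and also from those of the coordinate ring of a Schubert variety in a Grassmannian. It follows that some of these rings fail to have finite $F$-representation type in every positive characteristic.
\end{abstract}

\maketitle

\section{Introduction}

Standard monomial theory describes determinantal rings and Schubert varieties in a way that does not depend on the characteristic \cite{BV}. Several recent works ask how much of this order survives once Frobenius powers are brought in. Motivated by the cohomology of line bundles on flag varieties, Gao--Raicu--VandeBogert conjectured a character formula for determinantal ideals of $2\times n$ matrices modulo Frobenius \cite{GRV}, and Casabella--Yu proved it in characteristic two by constructing a basis of standard monomials \cite{CY}. Numerical invariants of the generic determinant modulo Frobenius are studied in \cite{BRRS,HMPT}. We show here that on the full class of rings for which standard monomial theory was first built, Frobenius is as complicated as it is on arbitrary rings.

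Let $\bk$ be an algebraically closed field and let $X$ be a generic $m\times n$ matrix. Given a sequence $\gamma=(1\leq\gamma_1<\cdots<\gamma_m\leq n)$, let $I_\gamma\subset\bk[X]$ be generated by the $i\times i$ minors of the first $\gamma_i-1$ columns, for $1\leq i\leq m$. Set
\[R_\gamma=\bk[X]/I_\gamma,\qquad G_\gamma=\bk[\,m\times m\text{ minors of }X\,]\subset R_\gamma.\]
Then $R_\gamma$ is the \emph{determinantal ring} cogenerated by the maximal minor with columns $\gamma$. The \emph{Schubert cycle} $G_\gamma$ is the homogeneous coordinate ring of a Schubert variety in the Grassmannian. Both are normal Cohen--Macaulay domains with bases of standard monomials \cite[\S\S5--6]{BV}.

Suppose that $\bk$ has characteristic $p>0$, and let $q=p^e$. For a $\bk$-algebra $R$, write $F^e_*R$ for $R$ viewed as a module over itself through $r\mapsto r^q$. This module governs all quotients of $R$ by $q^{\text{th}}$ Frobenius powers at once, because for every ideal $J$ we have
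\begin{equation}\label{eqn:mod frob}
F^e_*R\otimes_R R/J=F^e_*\bigl(R/J^{[q]}\bigr).
\end{equation}
We say that $R$ \emph{dominates} an algebra $A$ if there are an integer $e_0$ and a functor $\Theta$, composed of finitely many base changes, Hom's and Ext's, such that $F^e_*A$ is a direct summand of $\Theta(F^{e+e_0}_*R)$ for all $e$ (see Definition~\ref{def:dominate}). The functor does not depend on $e$. Our main result is a form of Murphy's law \cite{Vak} for Frobenius.

\begin{theorem}[Theorem~\ref{thm:main}]
For every finitely generated $\Z$-algebra $A_0$ there exist $m$, $n$ and $\gamma$ such that, over every algebraically closed field $\bk$ of positive characteristic, both $R_\gamma$ and $G_\gamma$ dominate $A_0\otimes\bk$.
\end{theorem}

The proof rests on a transfer theorem for quivers (Theorem~\ref{thm:transfer}). Consider the locus of pairs of representations $(M',M'')$ with $\dim\Hom(M',M'')\geq h$. We show that the ring of invariants of the quiver, with enough vectors and covectors added, dominates every strongly $F$-regular affine open subset of a component of this locus. We then apply the theorem twice. For bipartite quivers the loci are arbitrary and the invariant rings are Schubert singularities of type $A$. For linearly oriented quivers the loci include these singularities, and the invariant rings are charts on Schubert varieties in Grassmannians.

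\subsection{Finite $F$-representation type}

An algebra $R$ has \emph{finite $F$-representation type} (FFRT) if there is a finitely generated module $H$ such that every $F^e_*R$ is a direct summand of a finite direct sum of copies of $H$. For graded $R$ this says that, up to shift, only finitely many indecomposable modules occur in the $F^e_*R$. Smith--Van den Bergh introduced the notion and proved that invariant rings of linearly reductive groups have it. They also showed that a graded strongly $F$-regular ring with FFRT has a simple ring of differential operators \cite{SV}.

Takagi--Takahashi asked whether every determinantal ring has FFRT \cite[Question 1.4(1)]{TT}. Raedschelders--\v{S}penko--Van den Bergh proved FFRT for the Grassmannian of planes in $\bk^n$ when $p\geq\max\{n-2,3\}$. They conjectured it for the invariants of any reductive group, for almost all reductions modulo $p$ \cite[Conjecture 1.3]{RSV2}. Rings known to fail FFRT include cones over curves of positive genus and over other non-Fano varieties \cite{SV,Mal}, a strongly $F$-regular hypersurface of Singh--Swanson (see \cite[Remark 3.4]{TT}), and certain modular invariant rings of finite groups \cite{HS}.

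\begin{corollary}[Corollary~\ref{cor:ffrt}]
There exist $m$, $n$ and $\gamma$ such that, in every positive characteristic, neither $R_\gamma$ nor $G_\gamma$ has FFRT, and neither has a simple ring of differential operators.
\end{corollary}

Thus the question of Takagi--Takahashi has a negative answer for determinantal rings in the sense of \cite{BV}. We do not settle it for the narrower class of rings defined by all minors of one size; see \S\ref{subsec:generic}. The corollary also holds for a mixed ladder determinantal ring that is a ring of invariants of a product of general linear groups, contrary to the conjecture just mentioned.

The work closest to our method is \cite{RSV1,RSV2}, where the summands of $F^e_*R$ for the Grassmannian of planes are found from group cohomology supported on the locus of nontrivial stabilizers. We use cohomology of the same origin, but we compute only its lowest weights.

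\subsection{Outline}
Section~\ref{sec:prelim} collects the rules for domination and describes two families of quiver invariants by rank conditions. Section~\ref{sec:transfer} proves the transfer theorem, and \S\ref{sec:loci} constructs the two Hom loci to which it is applied. In \S\ref{sec:main} we deduce the main theorem and its corollary, and state the questions left open.

\subsection{Notation}
The following conventions hold from now on.
\begin{itemize}
\item $\bk$ is algebraically closed of characteristic $p>0$, and $q=p^e$
\item $\bk$-algebras are commutative and finitely generated, and loci are reduced
\item $\md R$ is the category of finitely generated $R$-modules
\item $F$ is the absolute Frobenius
\item $A\preceq R$ means that $R$ dominates $A$
\item $\Gamma$ is a finite quiver without oriented cycles, with vertices $s,t$ and arrows $a\colon s\to t$
\item $\Rep(\bd)$ is the space of representations of $\Gamma$ with dimension vector $\bd$
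\item $R(\Gamma,\bd,N)$ is the ring of framed quiver invariants
\item $\cH_h\subset\Rep(\bd')\times\Rep(\bd'')$ is the locus where $\dim\Hom(M',M'')\geq h$
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\begin{definition}\label{def:dominate}
A covariant functor $\md R\to\md A$ is \emph{standard} if it is a finite composite of functors of the forms
\[-\otimes_SS',\qquad \Hom_S(P,-),\qquad \Ext^i_S(-,S),\]
where $S\to S'$ is a map of $\bk$-algebras, $P\in\md S$ and $i\geq0$. We say that $R$ \emph{dominates} a module $T\in\md A$ if there are a standard functor $\Theta$ and an integer $e_0\geq0$ such that $F^e_*T$ is a direct summand of $\Theta(F^{e+e_0}_*R)$ for all $e\geq0$. When $T=A$ we write $A\preceq R$.
\end{definition}

Standard functors are additive. Hence $\preceq$ is transitive, and if $A\preceq R$ and $R$ has FFRT, then so does $A$.

A domain $A$ is \emph{strongly $F$-regular} if for every nonzero $g\in A$, the map $A\to F^e_*A$ sending $1$ to $g$ splits for some $e$. This property is local and ascends along smooth morphisms. It suffices to check the splitting for a single $g\neq0$ such that $A_g$ is regular, with $e\geq1$ \cite[Theorem 3.3]{HH}. Affine open subsets of Schubert varieties, and section rings of ample line bundles on Schubert varieties, are strongly $F$-regular \cite{LRT}. This covers $G_\gamma$, and it covers $R_\gamma$ by \cite[Theorem 5.5]{BV}.

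\subsection{Rules for domination}

\begin{lemma}\label{lem:easy}
We have $A\preceq R$ if $\Spec A$ is an open subscheme of $\Spec R$, or if $A$ is an algebra retract of $R$.
\end{lemma}

\begin{proof}
Take $\Theta=-\otimes_RA$. In the first case $\Theta(F^e_*R)=F^e_*A$. In the second case write $A=R/J$. The maps $A\to R/J^{[q]}\to A$ compose to the identity, and we conclude by \eqref{eqn:mod frob}.
\end{proof}

\begin{lemma}\label{lem:ass}
Suppose that $R$ dominates $T\in\md B$, and let $\fp\in\Ass T$. If $\Spec A$ is a nonempty open subset of $\Spec B/\fp$ and $A$ is strongly $F$-regular, then $A\preceq R$.
\end{lemma}

\begin{proof}
Let $T'\subset T$ be the submodule of elements killed by a power of $\fp$, and choose $j$ with $\fp^{[p^j]}T'=0$. Then $F^j_*T'$ is a $B/\fp$-module, and $T''=F^j_*T'\otimes_BA$ has positive rank. For $e\geq j$ we have
\[\Hom_B(B/\fp,F^e_*T)\otimes_BA=F^e_*T'\otimes_BA=F^{e-j}_*T'',\]
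so $R$ dominates $T''$. Choose a map $T''\to A$ sending some $y$ to an element $g\neq0$. For some $l$ the composite $A\to F^l_*T''\to F^l_*A$, $1\mapsto y\mapsto g$, splits. Thus $A$ is a direct summand of $F^l_*T''$.
\end{proof}

The next lemma reduces the main theorem to strongly $F$-regular domains. It uses the familiar device of adding products $uv$ to an equation; see \cite{Alh} for its relation to FFRT.

\begin{lemma}\label{lem:uv}
Let $A=\bk[x]/(g_1,\ldots,g_r)$, where $x$ is a finite set of variables. Introduce $4r$ new variables, and put
\[A'=\bk[x,u,v,u',v']/(h_1,\ldots,h_r),\qquad h_l=u_lv_l+u'_lv'_l-g_l.\]
Then $A'$ is a strongly $F$-regular domain, and $A\preceq A'$.
\end{lemma}

\begin{proof}
Let $P=\bk[x,u,v,u',v']$, $h=\prod h_l$ and $g=\prod u_l$. The monomials with all exponents less than $p$ form a basis of $F_*P$. Let $\varphi\colon F_*P\to P$ take the coefficient of $g\prod(u'_lv'_l)^{p-1}$. The map $y\mapsto\varphi(h^{p-1}y)$ preserves $(h_1,\ldots,h_r)$, so it induces a map $F_*A'\to A'$. The only term of $h^{p-1}$ divisible by $\prod(u'_l)^{p-1}$ is $\prod(u'_lv'_l)^{p-1}$, so this map sends $g$ to $1$. In particular $g$ is a nonzerodivisor: if $gy=0$, then $y$ is the image of $gy^p=0$. Since $A'_g$ is a localization of a polynomial ring, $A'$ is a strongly $F$-regular domain.

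Let $J\subset A'$ be generated by the new variables, so that $A'/J=A$. Give $u_l,u'_l$ degree $1$, give $v_l,v'_l$ degree $-1$, and give $x$ degree $0$. The component of $A'/J^{[q]}$ of degree $2r(q-1)$ is $A\cdot\prod(u_lu'_l)^{q-1}\cong A$. By \eqref{eqn:mod frob}, $F^e_*A$ is a direct summand of $F^e_*A'\otimes_{A'}A$.
\end{proof}

\subsection{Framed quiver invariants}

Fix a dimension vector $\bd$ for $\Gamma$ and an integer $N\geq\max d_s$, and put $V_s=\bk^{d_s}$. Let $W$ be the space of all tuples of linear maps
\[x_a\colon V_s\to V_t\quad(a\colon s\to t),\qquad v_s\colon\bk^N\to V_s,\qquad\psi_s\colon V_s\to\bk^N.\]
The group $G=\prod\GL(V_s)$ acts on $W$, and we set $R(\Gamma,\bd,N)=\bk[W]^G$.

\begin{lemma}\label{lem:paths}
The ring $R(\Gamma,\bd,N)$ is generated by the entries of the matrices $\psi_tx_{a_l}\cdots x_{a_1}v_s$, taken over all paths $a_1,\ldots,a_l$ from $s$ to $t$ of length $l\geq0$.
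\end{lemma}

\begin{proof}
Add a vertex $\infty$ of dimension $1$, with $N$ arrows to and $N$ arrows from each vertex. Then $W$ is the representation space of the new quiver. The extra factor $\GL_1$ does not change the invariants, because the diagonal scalars act trivially. By Donkin's theorem \cite{Don}, the invariants are generated by the coefficients of the characteristic polynomials of oriented cycles. Every cycle passes through $\infty$ and so has rank at most one. Only its trace can be nonzero, and the trace is a product of the stated entries.
\end{proof}

We need two instances. First let $\Gamma$ be \emph{complete bipartite}, with $\alpha$ sources, $\beta$ sinks, and one arrow from each source to each sink. Consider matrices made of $N\times N$ blocks, with one block column for each source, one block row for each sink, and one more block column and block row at the end. Let $D$ be the locus where block column $s$ has rank at most $d_s$ for each source $s$, and block row $t$ has rank at most $d_t$ for each sink $t$.

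\begin{proposition}\label{prop:D}
The ring $\bk[D]$ is a polynomial ring over $R(\Gamma,\bd,N)$.
\end{proposition}

\begin{proof}
Put $\psi_tx_av_s$ in block $(t,s)$, put the $\psi_tv_t$ in the last block column and the $\psi_sv_s$ in the last block row, and let the corner block be arbitrary. By Lemma~\ref{lem:paths} it suffices to show that the matrices obtained are exactly those of $D$. They clearly lie in $D$. Given a matrix in $D$, choose a surjection $v_s$ whose kernel is contained in the kernel of block column $s$, and an injection $\psi_t$ whose image contains the image of block row $t$. Then all blocks factor as required.
\end{proof}

Next let $\Gamma$ be the \emph{linear} quiver $1\to2\to\cdots\to\ell$. Consider matrices with $\ell\times\ell$ blocks of size $N\times N$. Let $L$ be the locus where, for each $s$, the submatrix in block rows $\geq s$ and block columns $\leq s$ has rank at most $d_s$. This is a one-sided mixed ladder determinantal variety.

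\begin{proposition}\label{prop:L}
The ring $\bk[L]$ is a polynomial ring over $R(\Gamma,\bd,N)$.
\end{proposition}

\begin{proof}
For $t\geq s$ put the matrix of the path from $s$ to $t$ in block $(t,s)$, and let the other blocks be arbitrary. The $s^{\text{th}}$ submatrix factors through $V_s$, so the result lies in $L$. Conversely, given a matrix in $L$, let $V^0_s\subset\bigoplus_{t\geq s}\bk^N$ be the image of its $s^{\text{th}}$ submatrix. Forgetting the summand $t=s$ maps $V^0_s$ to $V^0_{s+1}$. Let $v_s$ be the last block column of the submatrix, and let $\psi_s$ be the projection to the summand $t=s$. Enlarge $V^0_s$ to dimension $d_s$, extending all maps by zero. This point of $W$ recovers the blocks with $t\geq s$, and Lemma~\ref{lem:paths} applies.
\end{proof}

\section{Construction of Frobenius summands}\label{sec:transfer}

Fix dimension vectors $\bd'$ and $\bd''$ for $\Gamma$, and put $\bd=\bd'+\bd''$. Let $B$ be the coordinate ring of $\Rep(\bd')\times\Rep(\bd'')$. The \emph{Hom loci} $\cH_h$ are closed subsets of $\Spec B$.

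\begin{example}
Let $\Gamma$ have two vertices and three parallel arrows, with $\bd'=(1,1)$ and $\bd''=(6,3)$. Then $M'$ is a triple of scalars $y_l$, and $M''$ is a triple of $3\times6$ matrices $C_l$. A homomorphism $M'\to M''$ is a solution $(\xi,\eta)\in\bk^6\oplus\bk^3$ of the nine equations $C_l\xi=y_l\eta$. So $\cH_1$ is cut out by a $9\times9$ determinant, which is a cubic form in $y_1,y_2,y_3$.
\end{example}

Define the integers
\[u=\sum_sd'_sd''_s,\qquad c=u+\sum_{a\colon s\to t}d''_sd'_t,\qquad i_0=(c+1)2^u.\]
They do not depend on $\bk$. This section is devoted to the following theorem.

\begin{theorem}\label{thm:transfer}
Let $N>i_0+\max d_s$, and let $Z$ be an irreducible component of $\cH_h$ for some $h\geq1$. If $\Spec A$ is a nonempty open subset of $Z$ and $A$ is strongly $F$-regular, then $A\preceq R(\Gamma,\bd,N)$.
\end{theorem}

Write $R=R(\Gamma,\bd,N)$, and let $\fp\subset B$ be the ideal of $Z$. We first construct a supply of $B$-modules dominated by $R$, and then show that $\fp$ is associated to one of them.

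\subsection{The variety of extensions}

Write $V_s=V''_s\oplus V'_s$, with $V''_s=\bk^{d''_s}$ and $V'_s=\bk^{d'_s}$. For a point of $W$, let $\iota_s\colon V''_s\to V_s$ consist of the first $d''_s$ columns of $v_s$, and let $\sigma_s\colon V_s\to V'_s$ consist of the first $d'_s$ rows of $\psi_s$. We call the other columns and rows \emph{spare}. Let $f_1,\ldots,f_c\in R$ be the entries of the matrices
\[\sigma_s\iota_s\qquad\text{and}\qquad\sigma_tx_a\iota_s\quad(a\colon s\to t),\]
and let $J$ be the ideal they generate.

Let $W^\circ\subset W$ be the open set where all $v_s,\sigma_s$ are surjective and all $\psi_s,\iota_s$ are injective. It is the union of the principal open sets $W_g$, where $g\in R$ is a product over $s$ of $d_s\times d_s$ minors of $\psi_sv_s$ that involve the first $d'_s$ rows and the first $d''_s$ columns. On $W_g$ the chosen columns of $v_s$ form a basis of $V_s$, so $W_g\cong G\times\Spec R_g$. Hence $Q=\bigcup_g\Spec R_g$ is a smooth open subset of $\Spec R$, and $W^\circ\to Q$ is a $G$-torsor. Let $Y\subset Q$ be the subscheme defined by $J$.

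Let $E\subset W$ be the affine subspace where $\iota_s$ is the inclusion of $V''_s$, $\sigma_s$ is the projection onto $V'_s$, and
\[x_a=\begin{pmatrix}x''_a&z_a\\0&x'_a\end{pmatrix}.\]
Put $E^\circ=E\cap W^\circ$ and $S=\bk[E]$. Thus $S$ is a polynomial ring over $B=\bk[x',x'']$ in the entries of the $z_a$ and the spare coordinates. The stabilizer in $G$ of these $\iota_s,\sigma_s$ is the vector group $U=\bigoplus_s\Hom(V'_s,V''_s)$. An element $\xi\in U$ fixes $x'$ and $x''$, acts linearly on the spare coordinates, and sends
\begin{equation}\label{eqn:action}
z_a\mapsto z_a+\xi_tx'_a-x''_a\xi_s.
\end{equation}

\begin{lemma}\label{lem:torsor}
The morphism $(f_1,\ldots,f_c)\colon Q\to\mathbf{A}^c$ is smooth, and the natural map $\rho\colon E^\circ\to Y$ is a $U$-torsor.
\end{lemma}

\begin{proof}
At a point of $W^\circ$, varying $\sigma_s$ changes $\sigma_s\iota_s$ arbitrarily. Varying $x_a$ changes $\sigma_tx_a\iota_s$ arbitrarily and changes none of the other matrices. So the differential is surjective. The preimage of $Y$ in $W^\circ$ maps equivariantly to the variety of tuples of exact sequences $0\to V''_s\to V_s\to V'_s\to0$, which is $G/U$, and the fiber is $E^\circ$. This preimage is therefore $G\times^UE^\circ$, and it is a $G$-torsor over $Y$.
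\end{proof}

In particular, $Y$ is a scheme over $\Spec B$. We now introduce a grading. Let $\tau\in\bk^\times$ act on $W$ by multiplying the $\sigma_s$ by $\tau^{-1}$ and the spare rows and columns by $\tau^2$. This commutes with $G$, so it grades $R$ by \emph{weight}, and each $f_l$ has weight $-1$.

Follow this action by the element of $G$ that is the identity on each $V''_s$ and $\tau^{-1}$ on each $V'_s$. The combined action preserves $E$, and makes $\rho$ equivariant. It fixes $x'$ and $x''$, scales $z_a$ by $\tau$, and scales each spare coordinate by $\tau$, $\tau^2$ or $\tau^3$. Conjugation by it scales $U$ by $\tau$. Thus $S$ has nonnegative weights with $S_0=B$, and $U^*$ has weight $1$. We compute cohomology on $Y$ with the \v{C}ech complex of the cover by the sets $\Spec R_g$. The elements $g$ are homogeneous, so the cohomology is graded.

\begin{lemma}\label{lem:cohomology}
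Let $i\leq i_0$.
\begin{enumerate}
\item The natural map $H^i(U,S)\to H^i(Y,\cO_Y)$ is an isomorphism. Hence $H^i(Y,\cO_Y)_w$ is a finitely generated $B$-module for every weight $w$, and is zero for $w<0$.
\item If $P\in\md S$ is locally free on $E^\circ$, then $H^i(E^\circ,P)\cong\Ext^i_S(\Hom_S(P,S),S)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A point of $E$ lies outside $E^\circ$ exactly when, for some $s$, the spare columns do not span $V_s/V''_s$ or the spare rows do not span $(V''_s)^*$. Each of these loci is empty or has codimension $N-d_s+1\geq i_0+2$. Therefore $H^0(E^\circ,\cO)=S$, and $H^j(E^\circ,\cO)=0$ for $1\leq j\leq i_0$.

The isomorphism in (1) now follows from the spectral sequence $H^l(U,H^j(E^\circ,\cO))\Rightarrow H^{l+j}(Y,\cO_Y)$ of the torsor $\rho$. The other claims in (1) already hold for the terms $S\otimes\bk[U]^{\otimes l}$ of the Hochschild complex.

For (2), dualize a resolution of $\Hom_S(P,S)$ by finite free modules. On $E^\circ$ we obtain a resolution of $P$ by free sheaves. By the vanishing above, its global sections compute $H^i(E^\circ,P)$ for $i\leq i_0$.
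\end{proof}

\subsection{Low weights in Frobenius neighborhoods}

Let $\cM$ be the $c^{\text{th}}$ local cohomology sheaf of $\cO_Q$ along $Y$, and let $\cM_e\subset\cM$ be the subsheaf killed by $J^{[q]}$. Since the $f_l$ form a regular sequence, $\cM_e$ is generated by $(f_1\cdots f_c)^{-q}$ and is isomorphic to $\cO_Q/J^{[q]}$. The $q^{\text{th}}$ power map is a ring homomorphism
\begin{equation}\label{eqn:power}
\cO_Y\longrightarrow\cO_Q/J^{[q]}.
\end{equation}
We always view $\cM_e$ as an $\cO_Y$-module through \eqref{eqn:power}. Then $\cM_e$ is the restriction of $F^e_*R$ to $Y$, and $H^i(Y,\cM_e)$ is a $B$-module. We grade it by the weights coming from $\cM$.

\begin{proposition}\label{prop:low weights}
Let $i\leq i_0$ and $w<p^{e_1}$. Then $T=H^i(Y,\cM_{e_1})_w$ is a finitely generated $B$-module, and $R$ dominates $T$.
\end{proposition}

\begin{proof}
Say that a graded sheaf $\cN$ on $Y$ \emph{has weights $\geq b$} if it has an exhaustive increasing filtration whose quotients are copies of $\cO_Y$ generated in weights $\geq b$. By Lemma~\ref{lem:cohomology}(1), such a sheaf has no cohomology in weights $<b$ and degrees $\leq i_0$.

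The sheaf $\cM$ has a filtration with quotients $\cO_Y\cdot f_1^{-n_1}\cdots f_c^{-n_c}$, where all $n_l\geq1$, and the generator shown has weight $\sum n_l$. The subsheaf $\cM_e$ accounts for the finitely many quotients with all $n_l\leq q$. Since $B$ is finite over $B^{p^{e_1}}$, it follows that $T$ is finitely generated. It also follows that $\cM_e$ has weights $\geq0$, and that $\cM_e/\cM_{e_1}$ has weights $\geq p^{e_1}$ for $e\geq e_1$. Comparing the $B$-module structures, we get
\begin{equation}\label{eqn:stable}
H^i(Y,\cM_e)_w\cong F^{e-e_1}_*T\qquad(e\geq e_1).
\end{equation}

Consider the standard functor
\[\Theta(P)=\Ext^i_S\bigl(\Hom_S(P\otimes_RS,S),S\bigr)\otimes_SB,\]
where $B=S/S_{>0}$. As $Q$ is smooth, $F^e_*R$ is locally free on $Q$. Lemma~\ref{lem:cohomology}(2) and the projection formula for the affine map $\rho$ give
\[\Theta(F^e_*R)\cong H^i(Y,\cP_e)\otimes_SB,\qquad\text{where }\cP_e=\cM_e\otimes_{\cO_Y}\rho_*\cO_{E^\circ}.\]
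Grade $\cP_e$ by adding $q$ times the weight of the second factor to the weight of the first. Filtering $\rho_*\cO_{E^\circ}$ by polynomial degree along the fibers gives the quotients $\cO_Y\otimes\Sym^jU^*$ for $j\geq0$. Hence $\cP_e$ has weights $\geq0$, it contains $\cM_e$, and $\cP_e/\cM_e$ has weights $\geq q$.

Let $e\geq e_1$, so that $w<q$. Then $H^i(Y,\cP_e)_w=H^i(Y,\cM_e)_w$. Moreover, the submodule $S_{>0}\cdot H^i(Y,\cP_e)$ lives in weights $\geq q$. So the module \eqref{eqn:stable} is the weight $w$ component of $\Theta(F^e_*R)$. Since $B$ has weight $0$, this component is a direct summand.
\end{proof}

\subsection{A cohomology class supported on $Z$}

Replace $h$ by the value of $\dim\Hom(M',M'')$ at the generic point of $Z$. Then $Z$ is still a component of $\cH_h$, and $1\leq h\leq u$. The ring $H^*(Y,\cO_Y)$ is graded commutative, and $F$ acts on it by a ring endomorphism that preserves cohomological degree.

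\begin{lemma}\label{lem:lambda}
There is a class $\lambda\in H^\nu(Y,\cO_Y)$, with $1\leq\nu\leq2^u$, such that in $H^*(Y,\cO_Y)_\fp$:
\begin{enumerate}
\item $\lambda$ is killed by a power of $\fp$;
\item $(F^{j_1}\lambda)\cdots(F^{j_{c+1}}\lambda)\neq0$ whenever $j_1<\cdots<j_{c+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
A linear form on $U$ is a $1$-cocycle, so there is a map $B\otimes U^*\to H^1(U,S)=H^1(Y,\cO_Y)$. Let $\Xi$ be its image. By \eqref{eqn:action}, the entries of the matrices $\xi_tx'_a-x''_a\xi_s$ are coboundaries. Hence $\Xi$ is a quotient of a $B$-module whose fiber at $(M',M'')$ is $\Hom(M',M'')^*$. A prime $\fq\subsetneq\fp$ does not lie in $\cH_h$, so $\Xi_\fq$ is generated by fewer than $h$ elements.

For $y_1,\ldots,y_h\in H^1(Y,\cO_Y)$, define
\[\Lambda(y_1,\ldots,y_h)=\begin{cases}y_1\cdots y_h&\text{if $p$ is odd},\\[1ex]
\det\Bigl((F^jy_l)^{2^{h-1-j}}\Bigr)_{0\leq j<h,\ 1\leq l\leq h}&\text{if $p=2$},\end{cases}\]
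where products and powers are cup products. Its degree $\nu$ is $h$ or $2^h-1$ respectively. In both cases $\Lambda$ is additive in each argument and vanishes when two arguments agree. Multiplying one argument by $b\in B$ multiplies $\Lambda$ by $b$ or by $b^{2^{h-1}}$. Therefore $\Lambda$ vanishes on $\Xi_\fq$ for all $\fq\subsetneq\fp$, and every value of $\Lambda$ on $\Xi$ satisfies (1).

Let $\kappa$ be the residue field of $\fp$, and let $(M',M'')$ be the corresponding pair of representations over $\kappa$. Setting the $z_a$ and the spare coordinates to zero gives a $\kappa$-point of $E$. By \eqref{eqn:action} it is fixed by the linear subgroup $K=\Hom(M',M'')$ of $U_\kappa$. Evaluation at this point and restriction to $K$ give a ring homomorphism
\[H^*(U,S)_\fp\longrightarrow H^*(K,\kappa).\]
Choose $\eta_1,\ldots,\eta_h\in U^*$ that restrict to coordinates on $K\cong\mathbf{G}_a^h$. Let $y_l\in\Xi$ be the class of $\eta_l$, and put $\lambda=\Lambda(y_1,\ldots,y_h)$.

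The class $F^jy_l$ is represented by the cocycle $\eta_l^{p^j}$. In $H^*(\mathbf{G}_a^h,\kappa)$ the classes of these cocycles, for $1\leq l\leq h$ and $j\geq0$, freely generate an exterior algebra if $p$ is odd, and a polynomial algebra if $p=2$ \cite[I.4.27]{Jan}. The product in (2) has degree at most $i_0$, so it may be computed in $H^*(U,S)_\fp$. For odd $p$ its image is a product of distinct exterior generators. For $p=2$ its image is a product of determinants, and the entries of each determinant are powers of distinct variables. In either case the image is nonzero.
\end{proof}

We now pass from $\cO_Y$ to $\cM$. The argument is a variant of the ghost lemma for triangulated categories (see \cite{Chr}).

\begin{proposition}\label{prop:associated}
There exist $i\leq i_0$, $e_1\geq0$ and $w<p^{e_1}$ with $\fp\in\Ass H^i(Y,\cM_{e_1})_w$.
\end{proposition}

\begin{proof}
For a quasicoherent sheaf $\cN$ on $Q$ supported on $Y$, put
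\[\HH^i(\cN)=\varinjlim_{b\in B\setminus\fp}H^i(Y_b,\cN),\]
where $Y_b\subset Y$ is the open set $b\neq0$. This is the cohomology of a direct limit of \v{C}ech complexes, and that complex is an exact functor of $\cN$. We have $\HH^i(\cM_e)=H^i(Y,\cM_e)_\fp$ and $\HH^i(\cM)=\varinjlim_e\HH^i(\cM_e)$.

Represent $\lambda$ by a \v{C}ech cocycle, and let $\lambda_j$ be the cocycle with values in $\cO_Q/J^{[p^j]}$ obtained from it by \eqref{eqn:power}. Any cochain $y$ of $\cN$ is killed by $J^{[p^j]}$ for large $j$. For such $j$ the cup product $y\lambda_j$ is defined, and $d(y\lambda_j)=(dy)\lambda_j$. So a class $y\in\HH^i(\cN)$ determines classes $y\lambda_j\in\HH^{i+\nu}(\cN)$, in the sense that any two representatives of $y$ give the same result for all large $j$. In the same sense, this operation commutes with maps of sheaves and with connecting homomorphisms $\partial$. For $\cN=\cO_Y$ it is multiplication by $F^j\lambda$.

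We claim that there is a class $y\in\HH^i(\cM)$, with $i\leq c(\nu-1)$, such that $y\lambda_j\neq0$ for infinitely many $j$. Suppose not. The Koszul complex of $f_1,\ldots,f_c$ on $\cM$ is a resolution of $\cM_0\cong\cO_Y$. It breaks into exact sequences
\[0\longrightarrow\cK_l\longrightarrow\cM^{\oplus\binom cl}\longrightarrow\cK_{l+1}\longrightarrow0\qquad(0\leq l\leq c),\]
with $\cK_0=\cO_Y$ and $\cK_{c+1}=0$. For $l\leq c+1$ we construct $y_l\in\HH^{l(\nu-1)}(\cK_l)$ and $j_1<\cdots<j_l$ such that
\[\partial^ly_l=(F^{j_1}\lambda)\cdots(F^{j_l}\lambda).\]
Start with $y_0=1$. Given $y_l$ with $l\leq c$, our supposition shows that for all large $j$ the class $y_l\lambda_j$ maps to zero in the cohomology of $\cM^{\oplus\binom cl}$. For all large $j$ we also have $\partial^l(y_l\lambda_j)=(\partial^ly_l)(F^j\lambda)$. Take $j_{l+1}$ to be such a $j$, larger than the previous ones, and choose $y_{l+1}$ with $\partial y_{l+1}=y_l\lambda_{j_{l+1}}$. At the last step $y_{c+1}=0$, which contradicts Lemma~\ref{lem:lambda}(2). This proves the claim.

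Take $y$ as in the claim. Choose $j$ such that $y$ comes from some $y'\in\HH^i(\cM_j)$ and $y'\lambda_j$ has nonzero image in $\HH^{i+\nu}(\cM)$. The class $y'\lambda_j$ is the product of $y'$ with $\lambda$ for the $\cO_Y$-module structure of $\cM_j$. By Lemma~\ref{lem:lambda}(1) it is killed by a power of $\fp$. Some weight component of it, say of weight $w$, also has nonzero image in $\HH^{i+\nu}(\cM)$. For every $e_1\geq j$ this component gives a nonzero element of $(H^{i+\nu}(Y,\cM_{e_1})_w)_\fp$ that is killed by a power of $\fp$. Since $i+\nu\leq i_0$, it remains to take $e_1\geq j$ with $p^{e_1}>w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
By Propositions~\ref{prop:low weights} and~\ref{prop:associated}, the ring $R$ dominates a $B$-module that has $\fp$ as an associated prime. Now apply Lemma~\ref{lem:ass}.
\end{proof}

\section{Construction of Hom loci}\label{sec:loci}

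We apply Theorem~\ref{thm:transfer} in two cases:
\begin{enumerate}
\item for bipartite quivers, where we realize an arbitrary domain defined over $\Z$;
\item for linear quivers, where we realize the varieties $D$ of Proposition~\ref{prop:D}.
\end{enumerate}

\subsection{Case (1): bipartite quivers}

A \emph{configuration} in $\mathbf{P}^r$ consists of finitely many labels for points and for hyperplanes, together with a set of required incidences between them. Its realizations form a closed subset $\cI$ of a product of projective spaces. The following lemma is a version of von Staudt's constructions, which also underlie Mn\"ev's universality theorem and \cite{Vak}.

\begin{lemma}\label{lem:staudt}
For every finitely generated $\Z$-algebra $A_0$ there is a configuration in some $\mathbf{P}^r$ with the following property. Whenever $A=A_0\otimes\bk$ is reduced, $\cI$ has an open subset $\cI^\circ\cong\PGL_{r+1}\times\Spec A$. Over $\{1\}\times\Spec A$, each point and hyperplane is given by a vector in $A^{r+1}$ with some coordinate equal to $\pm1$.
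\end{lemma}

\begin{proof}
By adding generators for intermediate results, we may present $A_0$ with generators $x_1,\ldots,x_r$ and relations of the forms
\[x_i=1,\qquad x_i=x_j,\qquad x_i+x_j=x_l,\qquad x_ix_j=x_l,\]
where $i,j,l$ are distinct. Begin the configuration with $r+2$ points, and impose the open condition that they form a projective frame. This splits off the factor $\PGL_{r+1}$, and we may take the points to be $e_0,\ldots,e_r$ and $\mathbf{1}=\sum e_i$. Add the coordinate hyperplanes $e_i^*$, each determined by the coordinate points on it. Add one more point $z$, with the open condition $e_0^*(z)\neq0$, and write $z=e_0+\sum x_ie_i$.

Incidences with the $e_i$ and $e_i^*$ can force any chosen coordinates of a new point or hyperplane to vanish. In the following table we force all coordinates that are not displayed to vanish. The incidences on the right then determine the object on the left uniquely, for all values of the $x_i$.
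\[\begin{array}{l|l}
\text{new object}&\text{incident with}\\\hline
e_i^*-e_j^*\quad(0\leq i<j\leq r)&\mathbf{1}\\\hline
e_i+e_l&e_i^*-e_l^*\\
e_j+e_l&e_j^*-e_l^*\\
e_i^*+e_j^*-e_l^*&e_i+e_l,\quad e_j+e_l\\\hline
x_ie_0^*-e_i^*&z\\
e_0+x_ie_i+e_j+x_ie_l&x_ie_0^*-e_i^*,\quad e_0^*-e_j^*,\quad e_i^*-e_l^*\\
x_ie_j^*-e_l^*&e_0+x_ie_i+e_j+x_ie_l
\end{array}\]
We add the middle group of objects for each relation $x_i+x_j=x_l$, and the last group for each relation $x_ix_j=x_l$. Finally, for a relation of each of the four kinds we require $z$ to lie on
\[e_0^*-e_i^*,\qquad e_i^*-e_j^*,\qquad e_i^*+e_j^*-e_l^*,\qquad x_ie_j^*-e_l^*\]
respectively. These last incidences say exactly that $(x_1,\ldots,x_r)$ is a point of $\Spec A$.
\end{proof}

\begin{proposition}\label{prop:bipartite}
For every finitely generated $\Z$-algebra $A_0$ there are a complete bipartite quiver $\overline\Gamma$, a dimension vector $\bd$ and an integer $N$ such that $A\preceq R(\overline\Gamma,\bd,N)$ whenever $A=A_0\otimes\bk$ is a strongly $F$-regular domain.
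\end{proposition}

\begin{proof}
Take the configuration of Lemma~\ref{lem:staudt}, and define a quiver $\Gamma$ as follows. The sources are the point labels $s$ and one more vertex $o$. The sinks are the hyperplane labels $t$ and a copy $\hat s$ of each point label. There is an arrow from $o$ to every sink, an arrow $s\to\hat s$ for every point, and an arrow $s\to t$ for every incidence. Let $\bd'$ be $1$ at every vertex, and let
\[d''_o=r+1,\qquad d''_s=d''_{\hat s}=r,\qquad d''_t=1.\]

Let $\Omega\subset\Rep(\bd')\times\Rep(\bd'')$ be the open set where all scalars $x'_a$ are nonzero, the maps $x''_a$ leaving $o$ are surjective, and the maps $x''_{s\to\hat s}$ are invertible. On $\Omega$, the arrows just named determine a homomorphism $\xi\colon M'\to M''$ from its component $\xi_o\in\bk^{r+1}$. Namely, they force $\xi_s=\pi_s\xi_o$ and $\xi_t=\pi_t\xi_o$, where $\pi_s$ and $\pi_t$ are surjections with the same kernels as $x''_{o\to\hat s}$ and $x''_{o\to t}$. So a point of $\Omega$ lies in $\cH_{r+1}$ if and only if
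\[x''_{s\to t}\,\pi_s=x'_{s\to t}\,\pi_t\qquad\text{for every incidence }s\to t.\]
This equation says that $\ker\pi_s\subset\ker\pi_t$, and it then determines $x''_{s\to t}$. Hence taking kernels defines a map $\cH_{r+1}\cap\Omega\to\cI$. It is a Zariski locally trivial bundle whose fiber is a product of general linear groups.

Let $Z^\circ$ be the preimage of $\cI^\circ$. It is an irreducible affine open subset of $\cH_{r+1}$, so it is open in a component. It is smooth over $\Spec A$, so it is strongly $F$-regular. By the last assertion of Lemma~\ref{lem:staudt}, the map $Z^\circ\to\Spec A$ has a section. Put $\bd=\bd'+\bd''$, and take $N$ as in Theorem~\ref{thm:transfer}. That theorem and Lemma~\ref{lem:easy} give
\[A\preceq\bk[Z^\circ]\preceq R(\Gamma,\bd,N).\]
Finally, let $\overline\Gamma$ be the complete bipartite quiver with the same sources and sinks as $\Gamma$. Setting the new arrows to zero shows that $R(\Gamma,\bd,N)$ is a retract of $R(\overline\Gamma,\bd,N)$.
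\end{proof}

\subsection{Case (2): linear quivers}

For a linear quiver, the indecomposable representations are the interval modules. Each $\Rep(\bd)$ has finitely many orbits, and they are distinguished by the ranks of the composite maps. Every orbit closure is isomorphic to an affine open subset of a Schubert variety \cite{LM}, so it is strongly $F$-regular.

\begin{lemma}\label{lem:orbits}
Let $\Gamma$ be linear, and let $\bd'$ be the dimension vector of the direct sum $M'$ of all interval modules. For every orbit $O\subset\Rep(\bd'')$ with $\bd''\neq0$, some $\cH_h$ with $h\geq1$ has a component of the form $\overline{O_1}\times\overline O$, where $O_1\subset\Rep(\bd')$ is an orbit.
\end{lemma}

\begin{proof}
Write $\hom$ for $\dim\Hom$. Take $M''\in O$, put $h=\hom(M',M'')\geq1$, and choose a component of $\cH_h$ through $(M',M'')$. It is stable under both groups of base changes, so it equals $\overline{O_1}\times\overline{O_2}$ for the orbits of some representations $M_1$ and $M_2$. By semicontinuity, $\hom(I,M_2)\leq\hom(I,M'')$ for every interval module $I$. On the other hand,
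\[\sum_I\hom(I,M_2)=\hom(M',M_2)\geq\hom(M_1,M_2)\geq h=\sum_I\hom(I,M'').\]
So equality holds for every $I$. For the interval $[s,t]$, the number $\hom(I,M)$ is the dimension of the kernel of the composite map $M_s\to M_{t+1}$. Hence $M_2$ and $M''$ have the same ranks, and $O_2=O$.
\end{proof}

In the next proof we write rank conditions on northwest submatrices as conditions on a linear quiver, as in \cite{BF}.

\begin{proposition}\label{prop:linear}
For every variety $D$ as in Proposition~\ref{prop:D} there are a linear quiver $\Gamma_1$, a dimension vector $\bd_1$ and an integer $N_1$, all independent of $\bk$, such that $\bk[D]\preceq R(\Gamma_1,\bd_1,N_1)$.
\end{proposition}

\begin{proof}
The matrices $C_0$ in $D$ have size $n_1\times n_2$, where $n_1=(\beta+1)N$ and $n_2=(\alpha+1)N$. Put $r=n_1+n_2$, and consider $r\times r$ matrices
\[C=\begin{pmatrix}C_0&C_1\\C_2&C_3\end{pmatrix},\]
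so that $C_1$ and $C_2$ are square. Let $\rank_C(i,j)$ be the rank of the northwest $i\times j$ submatrix. Number the sources and the sinks by their block columns and block rows, and impose the conditions
\begin{equation}\label{eqn:nw}
\begin{aligned}
\rank_C\bigl(n_1+(s-1)N,\ sN\bigr)&\leq(s-1)N+d_s&&\text{for each source $s$},\\
\rank_C\bigl(tN,\ n_2+(t-1)N\bigr)&\leq(t-1)N+d_t&&\text{for each sink $t$}.
\end{aligned}
\end{equation}
If $C_1$ and $C_2$ are identity matrices, then \eqref{eqn:nw} says that $C_0\in D$. More generally, suppose that all leading principal minors of $C_1$ and $C_2$ are nonzero. Factor $C_i=L_iU_i$, with $L_i$ lower unitriangular and $U_i$ upper triangular. Northwest ranks do not change when we multiply by an invertible lower triangular matrix on the left or an invertible upper triangular matrix on the right. So \eqref{eqn:nw} says that $L_1^{-1}C_0U_2^{-1}\in D$.

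Let $\Gamma_1$ be the linear quiver with $2r$ vertices, and let $\bd''=(1,2,\ldots,r,r,\ldots,2,1)$. A representation has the form
\[\bk^1\xrightarrow{a_1}\bk^2\to\cdots\xrightarrow{a_{r-1}}\bk^r\xrightarrow{\ C'\ }\bk^r\xrightarrow{b_{r-1}}\cdots\to\bk^2\xrightarrow{b_1}\bk^1.\]
Let $\Sigma\subset\Rep(\bd'')$ be defined by \eqref{eqn:nw}, with $\rank_C(i,j)$ replaced by the rank of the composite from $\bk^j$ on the left to $\bk^i$ on the right.

Restrict to the open set where the top $j\times j$ minor of each $a_j$ and the left $j\times j$ minor of each $b_j$ are nonzero. Define invertible matrices by $g_1=g'_1=1$ and
\[g_{j+1}=\begin{pmatrix}a_jg_j&e_{j+1}\end{pmatrix},\qquad g'_{j+1}=\begin{pmatrix}g'_jb_j\\e_{j+1}^*\end{pmatrix}.\]
These base changes turn the $a_j$ into standard inclusions and the $b_j$ into standard projections. They turn $C'$ into $C=g'_rC'g_r$, and the composites into the northwest submatrices of $C$. We may use $(a,b,C)$ as coordinates on this open set. By the first paragraph, $\Sigma$ has an open subset $\Sigma^\circ\cong D\times\Omega$, where $\Omega$ is a nonempty affine open subset of an affine space.

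Since $D$ is irreducible, the closure of $\Sigma^\circ$ is a component of $\Sigma$. It is therefore an orbit closure $\overline O$, and $\Sigma^\circ$ is strongly $F$-regular. Take $\bd'$ and $O_1$ as in Lemma~\ref{lem:orbits}, and let $\Omega_1\subset O_1$ be a nonempty affine open subset. Then $\Omega_1$ is smooth, so $\Omega_1\times\Sigma^\circ$ is a strongly $F$-regular affine open subset of a component of a Hom locus. Put $\bd_1=\bd'+\bd''$, and take $N_1$ as in Theorem~\ref{thm:transfer}; these depend only on $r$. That theorem and Lemma~\ref{lem:easy} give
\[\bk[D]\preceq\bk[\Omega_1\times D\times\Omega]\preceq R(\Gamma_1,\bd_1,N_1).\qedhere\]
\end{proof}

\section{Proof of the main theorem and further questions}\label{sec:main}

It remains to pass from ladders to the rings of the introduction. That ladder determinantal varieties are charts on Schubert varieties goes back to Mulay \cite{Mul}; we include the short argument for the form that we need.

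\begin{lemma}\label{lem:chart}
For every variety $L$ as in Proposition~\ref{prop:L} there are $m$, $n$ and $\gamma$, independent of $\bk$, and a maximal minor $\Delta$ of $X$, such that
\[R_\gamma[\Delta^{-1}]\cong\bk[\GL_m\times L],\qquad G_\gamma[\Delta^{-1}]\cong\bk[L][\Delta^{\pm1}].\]
\end{lemma}

\begin{proof}
Put $m=\ell N$ and $n=2m$. For $1\leq s\leq\ell$, let $c_s=(2s-1)N$ and $r_s=(s-1)N+d_s$. Also let $c_0=r_0=0$, $c_{\ell+1}=n$ and $r_{\ell+1}=m$. Since $d_s\leq N$, we have $0\leq r_s-r_{s-1}\leq c_s-c_{s-1}$. Let $\gamma$ consist of the first $r_s-r_{s-1}$ integers after $c_{s-1}$, for $1\leq s\leq\ell+1$. Then $I_\gamma$ is the prime ideal of the locus where the first $c_s$ columns have rank at most $r_s$ for all $s$.

Divide $X$ into $2\ell$ block columns of width $N$, and let $\Delta$ be the minor formed by the even ones. A matrix with $\Delta\neq0$ is uniquely of the form
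\[g\cdot(C_1\mid I_1\mid C_2\mid I_2\mid\cdots\mid C_\ell\mid I_\ell),\]
where $g\in\GL_m$, the $I_s$ are the block columns of the identity matrix, and the $C_s$ are the block columns of an $m\times m$ matrix $C$. The rank of the first $c_s$ columns is $(s-1)N$ plus the rank of the part of $C$ in block rows $\geq s$ and block columns $\leq s$. This gives the first isomorphism. The maximal minors of $X$ are, up to sign, the products of $\Delta=\det g$ with the minors of $C$ of all sizes, and this gives the second.
\end{proof}

\begin{theorem}\label{thm:main}
For every finitely generated $\Z$-algebra $A_0$ there exist a ladder determinantal variety $L$ and data $m,n,\gamma$ such that, over every algebraically closed field $\bk$ of positive characteristic, each of $\bk[L]$, $R_\gamma$ and $G_\gamma$ dominates $A_0\otimes\bk$.
\end{theorem}

\begin{proof}
Put $A=A_0\otimes\bk$. Apply Lemma~\ref{lem:uv} to a presentation of $A_0$ with integer coefficients. This gives a $\Z$-algebra $A'_0$ such that, for every $\bk$, the ring $A'=A'_0\otimes\bk$ is a strongly F-regular domain with $A\preceq A'$. Propositions~\ref{prop:bipartite}, \ref{prop:D}, \ref{prop:linear} and~\ref{prop:L}, applied in this order together with Lemma~\ref{lem:easy}, give
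\[A\preceq A'\preceq R(\overline\Gamma,\bd,N)\preceq\bk[D]\preceq R(\Gamma_1,\bd_1,N_1)\preceq\bk[L].\]
By Lemmas~\ref{lem:chart} and~\ref{lem:easy}, we have $\bk[L]\preceq R_\gamma$ and $\bk[L]\preceq G_\gamma$. None of the quivers, dimension vectors or integers chosen depends on $\bk$.
\end{proof}

Every finitely generated $\overline{\mathbf{F}}_p$-algebra is a direct factor of some $A_0\otimes\overline{\mathbf{F}}_p$. Over this field, then, every algebra is dominated by a determinantal ring and by a Schubert cycle.

\begin{corollary}\label{cor:ffrt}
There exist $L$ and $m,n,\gamma$ such that the following hold in every positive characteristic, for $R$ equal to any of $\bk[L]$, $R_\gamma$ and $G_\gamma$.
\begin{enumerate}
\item For some standard functor $\Theta$, the set $\bigcup_e\Ass\Theta(F^e_*R)$ is infinite.
\item The ring $R$ does not have FFRT.
\item The ring of $\bk$-linear differential operators on $R$ is not simple.
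\end{enumerate}
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} to $A_0=\Z[t,x,y]/(xy(x-y)(x-ty))$, and put $A=A_0\otimes\bk$. Katzman showed that $\bigcup_e\Ass A/(x^q,y^q)$ is infinite in every positive characteristic \cite{Kat}. Following the functor of the theorem by $-\otimes_AA/(x,y)$ and using \eqref{eqn:mod frob}, we obtain (1). If $R$ had FFRT with respect to a module $H$, then the set in (1) would be contained in the finite set $\Ass\Theta(H)$. This proves (2).

The ring of differential operators is $\bigcup_e\End_{R^{p^e}}(R)$ (see \cite{SV}). As $R$ is strongly $F$-regular, it contains an $R^p$-linear projection $\pi$ of $R$ onto $R^p$. If it were simple, we could write $1=\sum_l\delta_l\pi\delta'_l$, with all operators linear over $R^{p^{e_0+1}}$ for some $e_0$. For every $e\geq e_0$, this identity would make $F^{e+1}_*R$ a direct summand of a sum of copies of $F^{e+1}_*(R^p)\cong F^e_*R$. By induction $R$ would have FFRT, contrary to (2).
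\end{proof}

By Proposition~\ref{prop:L}, the ring $\bk[L]$ is the ring of invariants of a product of general linear groups acting on a representation defined over $\Z$. So part (2) also contradicts \cite[Conjecture 1.3]{RSV2}.

\subsection{Generic determinantal rings}\label{subsec:generic}

The ring defined by all minors of one size of a generic square matrix is $R(\Gamma,\bd,N)$ for the quiver with one vertex and no arrows. For this quiver $B=\bk$, and Theorem~\ref{thm:transfer} gives no information. Our method therefore does not decide whether these rings, or the coordinate rings of Grassmannians, have FFRT. Corollary~\ref{cor:ffrt} does show that a positive answer cannot be proved by the usual induction of standard monomial theory over all the rings $R_\gamma$ or $G_\gamma$.

\subsection{Small examples}

The matrices produced by our proof are very large, and we have not tried to make them smaller. On the other hand, rings defined by $2\times2$ minors are toric and have FFRT \cite{SV}, and matrices with two rows admit the explicit descriptions of \cite{CY,RSV2}. We do not know the least number of rows, or the least number of rank conditions, for which $R_\gamma$ can fail to have FFRT.

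\begin{thebibliography}{HMPT}

\bibitem[Alh]{Alh} K. Alhazmy, \emph{On the finite $F$-representation type and $F$-signature of hypersurfaces}, arXiv:1608.05287.

\bibitem[BRRS]{BRRS} B. Betti, C. Raicu, F. Romeo and J. Singh, \emph{Diagonal $F$-thresholds for determinants and Pfaffians}, arXiv:2602.05761.

\bibitem[BV]{BV} W. Bruns and U. Vetter, \emph{Determinantal rings}, Lecture Notes in Math. 1327, Springer, 1988.

\bibitem[BF]{BF} A. S. Buch and W. Fulton, \emph{Chern class formulas for quiver varieties}, Invent. Math. 135 (1999), 665--687.

\bibitem[CY]{CY} L. Casabella and T. Yu, \emph{Standard monomial theory modulo Frobenius in characteristic two}, arXiv preprint, 2023.

\bibitem[Chr]{Chr} J. D. Christensen, \emph{Ideals in triangulated categories: phantoms, ghosts and skeleta}, Adv. Math. 136 (1998), 284--339.

\bibitem[Don]{Don} S. Donkin, \emph{Polynomial invariants of representations of quivers}, Comment. Math. Helv. 69 (1994), 137--141.

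\bibitem[GRV]{GRV} Z. Gao, C. Raicu and K. VandeBogert, \emph{Some questions arising from the study of cohomology on flag varieties}, arXiv:2308.04334.

\bibitem[HS]{HS} M. Hashimoto and A. K. Singh, \emph{Frobenius representation type for invariant rings of finite groups}, arXiv:2312.11786.

\bibitem[HH]{HH} M. Hochster and C. Huneke, \emph{Tight closure and strong $F$-regularity}, M\'em. Soc. Math. France 38 (1989), 119--133.

\bibitem[HMPT]{HMPT} H. Huang, C. Meng, S. Pande and Y. Tarasova, \emph{The $F$-signature of determinantal rings}, arXiv:2609.32955.

\bibitem[Jan]{Jan} J. C. Jantzen, \emph{Representations of algebraic groups}, 2nd ed., Amer. Math. Soc., 2003.

\bibitem[Kat]{Kat} M. Katzman, \emph{Finiteness of $\bigcup_e\operatorname{Ass}F^e(M)$ and its connections to tight closure}, Illinois J. Math. 40 (1996), 330--337.

\bibitem[LM]{LM} V. Lakshmibai and P. Magyar, \emph{Degeneracy schemes, quiver schemes, and Schubert varieties}, Internat. Math. Res. Notices 1998, no. 12, 627--640.

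\bibitem[LRT]{LRT} N. Lauritzen, U. Raben-Pedersen and J. F. Thomsen, \emph{Global $F$-regularity of Schubert varieties with applications to $\mathcal{D}$-modules}, J. Amer. Math. Soc. 19 (2006), 345--355.

\bibitem[Mal]{Mal} D. Mallory, \emph{Finite $F$-representation type for homogeneous coordinate rings of non-Fano varieties}, \'Epijournal G\'eom. Alg\'ebrique 7 (2023), Art. 21.

\bibitem[Mul]{Mul} S. B. Mulay, \emph{Determinantal loci and the flag variety}, Adv. Math. 74 (1989), 1--30.

\bibitem[RSV1]{RSV1} T. Raedschelders, \v{S}. \v{S}penko and M. Van den Bergh, \emph{The Frobenius morphism in invariant theory}, Adv. Math. 348 (2019), 183--254.

\bibitem[RSV2]{RSV2} T. Raedschelders, \v{S}. \v{S}penko and M. Van den Bergh, \emph{The Frobenius morphism in invariant theory II}, Adv. Math. 410 (2022); arXiv:1901.10956.

\bibitem[SV]{SV} K. E. Smith and M. Van den Bergh, \emph{Simplicity of rings of differential operators in prime characteristic}, Proc. London Math. Soc. 75 (1997), 32--62.

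\bibitem[TT]{TT} S. Takagi and R. Takahashi, \emph{$D$-modules over rings with finite $F$-representation type}, Math. Res. Lett. 15 (2008), 563--581.

\bibitem[Vak]{Vak} R. Vakil, \emph{Murphy's law in algebraic geometry: badly-behaved deformation spaces}, Invent. Math. 164 (2006), 569--590.

\end{thebibliography}

\end{document}
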